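# The Koszul property of $K^M_*/p$ for large $p$, with applications to generic splitting varieties

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. A bounded Koszul property for $K^M_*/p$. 3. A Borsuk–Ulam theorem for Kummer extensions. 4. Descent of bar cycles. 5. Reduction to subspaces of small dimension. 6. Proof of the main theorem. 7. Some applications.

## 1. Introduction

Let $F$ be a field of characteristic different from $p$ whose absolute Galois group is a pro-$p$ group. Such fields are called *$p$-special*. By the norm residue theorem [V2], the cohomology of $F$ is the quadratic algebra $K^M_*(F)/p$. Positselski and Vishik [PV] showed that this theorem follows from its low-degree cases if the algebra is Koszul, and Positselski conjectured that it is Koszul for every field containing the $p$-th roots of unity (see [P]). We prove the Koszul property of all $p$-special fields in any given weight, for all but finitely many $p$, together with a polynomial bound (Theorem 2.1).

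The conjecture is known for local and global fields [P] and for Galois groups of elementary type [MPQT]. By [Ps], the latter case covers all fields with $F^*/p$ finite. These proofs use a description of the algebra. We make no finiteness assumption on $F$.

The argument has three parts. Morava K-theory provides Kummer extensions whose generators behave, on a bounded set of classes, like independent uniformizers. The Koszul property descends along such extensions. Finally, over fields in which symbol lengths are short, every homology class decomposes into classes involving few generators. Together these give an induction on the number of generators.

There are two further applications, for $p$ large in terms of $n$ alone. A vanishing sum of $r$ symbols of degree $n$ vanishes because of polynomially many relations of degree two. Moreover, *every* class of degree $n$ has a generic splitting variety. For symbols such varieties are the norm quadrics used in [OVV] and the varieties of Rost [R], [SJ]; for degree two see [K].

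The full conjecture is not proved here. For a fixed $p$ we obtain finitely many weights, we obtain nothing new for $p=2$, and the Koszul statement concerns only $p$-special fields.

Isotropy in Morava K-theory comes from [Vi2], [DV], and related field extensions are studied in [LS]. Our use of equivariant powers follows Rost's construction of norm varieties [R] and Vishik's symmetric operations [Vi1]. The link between power operations and isogenies is due to Quillen [Q] and Ando [A]. Section 4 is modelled on the lifting of the Koszul property along regular linear forms [BF].

## 2. A bounded Koszul property for $K^M_*/p$

The prime $p$ is odd and all fields contain $\mu_p$. Put $H^*(F)=K^M_*(F)/p$. For a subspace $V\subset H^1(F)$ let $A(V)$ be the subalgebra it generates. For a connected graded algebra $A$ let $B(A)$ be the weight $n$ part of the reduced bar complex,
$$B_i(A)=\bigoplus_{j_1+\dots+j_i=n,\ j_k>0}A_{j_1}\otimes\dots\otimes A_{j_i}.$$
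Its homology is $\operatorname{Tor}^A_{i,n}(\mathbb F_p,\mathbb F_p)$, which we write $\operatorname{Tor}^A_{i,n}$.

**Theorem 2.1.** *For every $n$ there are constants $p_n$, $C_n$ with the following property. Let $p\ge p_n$, let $F$ be $p$-special, and let $V\subset H^1(F)$ have dimension at most $N$, where $N\ge2$. Then there is a subspace $W\supset V$ with $\dim W\le N^{C_n}$ such that*
$$\operatorname{Tor}^{A(V)}_{i,n}\to\operatorname{Tor}^{A(W)}_{i,n}$$
*is zero for all $i\ne n$.*

Only the range $2\le i<n$ needs proof, so the theorem is trivial for $n\le2$. We take the $p_n$ increasing.

We may assume that $\operatorname{char}F=0$. Indeed, $H^*(F)$ depends only on the Galois group. In positive characteristic, take the fraction field of the Witt vectors of the perfect closure of $F$, and adjoin a compatible system of $p$-power roots of a uniformizer. A Sylow $p$-subgroup of the absolute Galois group of this field is isomorphic to that of $F$. All fields have characteristic zero until Section 7.

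For $F$ $p$-special and $E=F(\sqrt[p]d)$ of degree $p$, the sequence
$$H^j(E)\xrightarrow{\operatorname{Tr}}H^j(F)\xrightarrow{\ d\ }H^{j+1}(F)\to H^{j+1}(E)\tag{1}$$
is exact ([V1, Proposition 5.2] together with [V2]).

A quantity is *polynomial* in some parameters if it is bounded by a power of two plus their sum, with exponent depending only on $n$. In particular the exponent does not depend on $p$ or on the field.

**Lemma 2.2.** *Suppose that Theorem 2.1 holds in weights $<n$, and in weight $n$ for a given $V$. Then there is $W\supset V$, of dimension polynomial in $\dim V$, such that for $j\le n$ the kernel of $\Lambda^jV\to H^j(F)$ lies in the ideal of $\Lambda W$ generated by $\ker(\Lambda^2W\to H^2(F))$.*

**Proof.** Let $\mathfrak r(W)$ be the kernel of the map from the tensor algebra of $W$ to $A(W)$. Then $\operatorname{Tor}_2^{A(W)}=\mathfrak r/(W\mathfrak r+\mathfrak rW)$, naturally in $W$. So for $3\le j\le n$ the theorem gives $\mathfrak r_j(V)\subset W\mathfrak r_{j-1}(W)+\mathfrak r_{j-1}(W)W$. Repeat this in weight $j-1$, and so on. ∎

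The plan is as follows. We enlarge $F$ to an "$m$-closed" field, with $m$ about $\log N$. There a bar cycle bounds for reasons that involve only a power of $\log N$ generators at a time (Section 5). We then trade the enlargement for a Kummer extension (Section 3) and descend (Section 4).

## 3. A Borsuk–Ulam theorem for Kummer extensions

Let $\Omega$ be algebraic cobordism over a field $k$ and $\mathbb L=\Omega(k)$ the Lazard ring [LM]. For $m\ge1$ put $h_m=\Omega\otimes_{\mathbb L}\mathbb F_p[v^{\pm1}]$. Here $v$ has dimension $p^m-1$, and the formal group law $\mathcal F$ is the Honda law, with $[p](x)=vx^{p^m}$.

A projective $k$-scheme $X$ is *$m$-isotropic* if $h_m(X)\to h_m(k)$ is nonzero. By the generalized degree formula [LM, Theorem 4.4.7], $\Omega(X)$ is generated over $\mathbb L$ by arbitrarily chosen resolutions of the integral closed subschemes of $X$. So an $m$-isotropic $X$ receives a morphism from a smooth projective variety of dimension at most $\dim X$ with nonzero class in $h_m(k)$.

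**Lemma 3.1.** *Let $Z$ be smooth, integral and quasi-projective, and let $Z'\to Z$ be projective with $m$-isotropic generic fibre. Then $h_m(Z')\to h_m(Z)$ is onto.*

**Proof.** The image is an ideal containing an element which restricts to $1$ at the generic point. This element differs from $1$ by a combination of classes of positive codimension, and these are nilpotent. ∎

Fix a smooth quasi-projective variety $S$. For $Z$ projective over $S$, let $\mathcal J(Z)\subset h_m(S)$ be the image of $h_m(Z)$. An *$S$-field* is a finitely generated extension $K/k$ with a morphism $\operatorname{Spec}K\to S$. A *model* of $K$ is a smooth integral $Z$, projective over $S$, with function field $K$.

By Lemma 3.1 all models give the same ideal, denoted $\mathcal J(K)$. It lies in $\mathcal J(Z)$ whenever the $S$-scheme $Z$ has a $K$-point. The degree formula gives
$$\mathcal J(Z)=\sum_{z\in Z}\mathcal J(k(z)).\tag{2}$$

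Call a finitely generated extension *$m$-light* if its smooth projective models are $m$-isotropic. An arbitrary extension is $m$-light if all its finitely generated subextensions are. The following facts are immediate.

- A projective scheme is $m$-isotropic if and only if it has a point over an $m$-light extension.
- Extensions of degree prime to $p$ are light. Those of degree $p$ are not, so light extensions are injective on $H^1$.
- If $K_1/K$ is finitely generated and $m$-light, then $\mathcal J(K_1)=\mathcal J(K)$ by Lemma 3.1. In particular, lightness is transitive.

A field is *$m$-closed* if every $m$-isotropic scheme over it has a rational point.

If a smooth integral variety $X/k$ has a rational point, then $k(X)$ embeds in an iterated Laurent series field over $k$. This gives a ring homomorphism $H^*(k(X))\to H^*(k)$ which is the identity on $H^*(k)$. We call it a *specialization*.

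**Lemma 3.2.**

1. *Every field has an $m$-light extension which is $m$-closed.*
2. *An $m$-closed field is $p$-special, and its finite extensions are $m$-closed. A $1$-closed field has $H^j=0$ for $j\ge2$.*
3. *Let $K/k$ be finitely generated and $m$-light. If $k$ is $m$-closed, or if $k$ is $p$-special and $\operatorname{trdeg}K/k<p^m-1$, there is a specialization $H^*(K)\to H^*(k)$.*

**Proof.** For (1), adjoin points to $m$-isotropic schemes by transfinite induction.

For (2), a closed field has no nontrivial extension of degree prime to $p$, since these are light. The Weil restriction of a smooth projective $Y$ along an extension of degree $r$ has class $[Y]^r$, which gives the second claim. The Severi–Brauer variety of a symbol is $1$-isotropic, since $[\mathbb P^{p-1}]\ne0$ in $h_1(k)$.

For (3), a smooth projective model has a rational point. In the second case this is because $h_m(k)$ vanishes in dimensions $1,\dots,p^m-2$. ∎

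Now fix $s,M\ge1$ and put
$$q=p^M,\qquad \Gamma=\mu_p^s,\qquad U=(\mathbb A^q\setminus0)^s,\qquad S=U/\Gamma.$$
The ideals $\mathcal J$ will be taken in the theory $h_M$.

The $\Gamma$-torsor $U\to S$ has algebra $\mathcal E=\bigoplus_\chi\mathcal L_\chi$, where $\chi$ runs over the characters of $\Gamma$. Put $t_\chi=c_1(\mathcal L_\chi)$, and let $t_1,\dots,t_s$ correspond to the basic characters. Each factor of $S$ is the complement of the zero section of $\mathcal O(-p)$ on $\mathbb P^{q-1}$. Hence
$$R:=h_M(S)=\mathbb F_p[v^{\pm1}][t_1,\dots,t_s]/(t_1^q,\dots,t_s^q),\qquad h_M(X\times S)=h_M(X)\otimes R.$$

Put $e=\prod_{\chi\ne0}t_\chi$. An $S$-field $K$ *has capacity $J$* if $e^J\mathcal J(K)\ne0$.

The torsor over $K$ is $K'=K(\delta_1,\dots,\delta_s)$, with $\delta_i^p=d_i\in K^*$. For $I\subset\{1,\dots,s\}$ put $K^I=K(\delta_i:i\notin I)$.

Suppose that $K$ has capacity $1$. Then $K'$ is a field, since otherwise some $\mathcal L_\chi$ with $\chi\neq0$ would be trivial on a model of $K$. Also $K/k$ is $M$-light: if $X$ is a smooth projective variety with function field $K$, then $\mathcal J(X\times S)\supset\mathcal J(K)\ne0$.

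We need the power operation $P$ in complex cobordism attached to the regular action of $\Gamma$ [Q], [A], followed by the map to Morava K-theory. It has the following properties.

- It is natural and multiplicative.
- It is additive modulo transfers from proper subgroups, and these transfers are killed by $e$.
- It sends a first Chern class $x$ to $f(x)=\prod_\chi\mathcal F(x,t_\chi)$.
- For $Y$ smooth and projective, $P([Y])$ is the class of $(Y^\Gamma\times U)/\Gamma\to S$.

The last class can be computed topologically, because $R$ does not depend on $k$ and embeds in the Morava K-theory of $S(\mathbb C)$.

Thus $P$ induces a ring homomorphism $\mathbb L\to\bar R=R/\operatorname{Ann}(e)$, and $f$ is a homomorphism from $\mathcal F$ to the formal group law which it classifies. Note that $f'(0)=e$.

**Theorem 3.3.** *Let $K$ have capacity $J\ge3$, and let $g\in H^1(K^I)$. Then $K$ has a finite extension $K_1$ of capacity $J-2$ over which $g$ becomes monomial:*
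$$g=c+\sum_{i\notin I}\chi_i\delta_i\ \text{ in }H^1(K_1^I),\qquad c\in H^1(K_1),\ \chi_i\in\mathbb F_p.$$

**Proof.** Represent $g$ by an element of $K^I$. Choose a model $Z$ on which the line $Kg$ extends to a line subbundle $\mathcal N\subset\mathcal E_Z$, and put $\zeta=c_1(\mathcal N^*)$. The locus $Z_\chi$ where $\mathcal N=\mathcal L_\chi$ is the zero set of a section of a bundle with Euler class $\prod_{\psi\ne\chi}\mathcal F(\zeta,t_\psi)$. By localization this class comes from $h_M(Z_\chi)$.

The element $f'(\zeta)$ lies in the ideal generated by these Euler classes. Since $f$ is a homomorphism, $f'(x)$ is $f'(0)=e$ times a unit in $\bar R[[x]]$. So $e^2$ lies in that ideal too, and
$$e^2\mathcal J(K)\subset\sum_\chi\mathcal J(Z_\chi).$$
By (2), some $z\in Z_\chi$ has residue field of capacity $J-2$.

Since $\mathcal N$ lies in the subalgebra corresponding to $K^I$, so does $\mathcal L_\chi$. Therefore $g=c\,\delta^\chi u$, where $c\in K^*$ and $u$ is a section of this subalgebra near $z$, congruent to $1$ modulo $\mathfrak m_z$. The unit $u$ is a $p$-th power on a connected étale neighbourhood of $z$ with trivial residue extension. Let $K_1$ be the function field of this neighbourhood.

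As $z$ is a regular point, every projective $S$-scheme with a $K_1$-point has a $k(z)$-point. Hence $\mathcal J(K_1)\supset\mathcal J(k(z))$. ∎

**Theorem 3.4.** *Let $X$ be $m$-isotropic, with $\dim X\le\nu(p^m-1)$ and $1\le\nu\le J:=(p^m-1)/2$. Suppose that either*

*(a) $s=1$ and $M=m+1$, or*

*(b) $s=\nu$ and $M\ge m+s$.*

*Then there is an $S$-field $K$ of capacity $J$ with $X(K')\ne\emptyset$.*

**Proof.** Let $\sum a_jx^j$ be the universal $p$-series. Put $v_k=a_{p^k}$ and $\mathfrak p_k=(v_0,\dots,v_{k-1})$.

The image of $\Omega(X)$ in $\mathbb L/\mathfrak p_m$ is stable under the Landweber–Novikov operations, and it is nonzero in some dimension at most $\dim X$. A nonzero element of least dimension is primitive, hence a scalar multiple of a power of $v_m$ [L]. So there is a smooth projective $Y\to X$ with $[Y]\equiv v_m^\nu$ modulo $\mathfrak p_m$. Applying (2) to $(Y^\Gamma\times U)/\Gamma$, we see that it suffices to prove $e^JP([Y])\ne0$.

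Since $f$ is a homomorphism,
$$f(vx^q)=\sum_jP(a_j)f(x)^j\quad\text{in }\bar R[[x]].\tag{3}$$
For $k<M$, the coefficient of $x^{p^k}$ shows that $e^{p^k}P(v_k)$ lies in the ideal of $\bar R$ generated by $P(\mathfrak p_k)$. Also $P(v_0)=0$ in $\bar R$. So $e^{1+p+\dots+p^{m-1}}$ kills $P(\mathfrak p_m)$ in $R$, and
$$e^JP([Y])=e^JP(v_m)^\nu.$$

We compute the lowest term in $v$. All classes involved lie in $R_0[v]$, where $R_0=\mathbb F_p[t]/(t_1^q,\dots,t_s^q)$. For $j\ge2$ the class $P(a_j)$ has negative degree, so $P(a_j)\equiv vg_j$ modulo $v^2$ for some $g_j\in R_0$.

Modulo $v$, the series $f$ becomes the additive polynomial $f_0=\prod_\chi(x+\sum\chi_it_i)$. The class $e$ becomes $e_0=\pm\Delta^{p-1}$, where $\Delta=\det(t_i^{p^{j-1}})$. Multiplying (3) by $e$ and taking the coefficient of $v$ gives
$$e_0^2x^q=e_0\sum_{j\ge2}g_jf_0^j.\tag{4}$$

For a power $Q$ of $p$, let $r_Q\in\mathbb F_p[t][x]$ be the remainder of $x^Q$ modulo $f_0$. It is an additive polynomial. Let $\lambda_Q$ be its coefficient at $x^{p^{s-1}}$; this is one of the Schur functions over $\mathbb F_p$ of [M]. Since $r_Q(t_i)=t_i^Q$, Cramer's rule gives
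$$\Delta r_Q\equiv0\pmod{t_1^Q,\dots,t_s^Q}.\tag{5}$$
From $r_Q^p=\lambda_Q^pf_0+r_{pQ}$ we get
$$x^q=r_q+\sum_{0\le k<M}\lambda_{q/p^{k+1}}^{p^{k+1}}f_0^{p^k}.$$

By Weierstrass division $R_0[[x]]$ is free over $R_0[[f_0]]$, so we may compare the coefficients of $f_0^{p^m}$ in (4). With $a=p^{m+1}$ and $Q=q/a$, we find $e_0g_{p^m}=e_0^2\lambda_Q^a$. Therefore
$$e^JP(v_m)^\nu\equiv v^\nu e_0^{J+\nu}\lambda_Q^{\nu a}\pmod{v^{\nu+1}}.$$
Here $e_0^{J+\nu}$ divides $\Delta^{a-1}$.

In case (a) we have $\lambda_Q=1$ and $\Delta^{a-1}=t_1^{q-1}\ne0$. In case (b) we need the following statement, for all powers $a$ and $Q$ of $p$ with $Q\ge p^{s-1}$:
$$\Delta^{a-1}\lambda_Q^{sa}\notin(t_1^{aQ},\dots,t_s^{aQ}).\tag{6}$$

For $s=1$ the left side is $t_1^{aQ-1}$. For $s>1$, let a tilde denote the corresponding objects for $t_1,\dots,t_{s-1}$. We have $r_Q=\tilde r_Q+\lambda_Q\tilde f_0$ and $\Delta=\pm\tilde\Delta\tilde f_0(t_s)$. Evaluating at $x=t_s$ and using (5) for $\tilde r_Q$, we get
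$$(\Delta/t_s)\lambda_Q\equiv\pm\tilde\Delta\,t_s^{Q-1}\pmod{t_1^Q,\dots,t_{s-1}^Q}.$$
At $t_s=0$ we have $f_0=\tilde f_0^{\,p}$, so $\lambda_Q=\tilde\lambda_{Q/p}^{\,p}$ there. Hence $\Delta/t_s$ times the left side of (6) is congruent to
$$\pm t_s^{aQ-1}\,\tilde\Delta^a\,\tilde\lambda_{Q/p}^{(s-1)pa}.$$
This is nonzero by (6) for the triple $(s-1,\,pa,\,Q/p)$. ∎

## 4. Descent of bar cycles

Consider the statement

**(L$_{j,m}$)** *Every element of $H^j$ of an $m$-closed field lies in some $A(W)$ with $\dim W\le(2m)^{j-1}$.*

It is trivial for $j=1$, and it holds for $m=1$ by Lemma 3.2.

In this section we assume Theorem 2.1 in weights $<n$, and (L$_{j,M}$) for $j<n$. Let $K$ be an $S$-field. We shall replace it by extensions of two kinds.

- Finitely generated $M$-light extensions, which preserve capacity.
- Extensions given by Theorem 3.3, each of which *costs* $2$.

The capacity is always assumed to exceed the total cost. By Lemma 3.2, after an extension of the first kind we may apply (1), (L$_{j,M}$) and the lower-weight theorem to any finite set of data over the fields $K^I$.

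**Theorem 4.1.** *Let $V\subset H^1(K)$ have dimension at most $w$, and let $\xi\in B_i(A(V))$ be a cycle, $2\le i<n$. Suppose that over $K'$ it bounds in $B(A(W'))$, with $\dim W'\le w$. Then, at a cost polynomial in $w,s,M$, we can extend $K$ so that $\xi$ bounds over $K$ in $B(A(W))$, with $\dim W$ polynomial in $w$ and $s$ only.*

We need four lemmas. Write $d_I$ and $\delta_I$ for the products of the $d_i$ and of the $\delta_i$ over $i\in I$.

**Lemma 4.2.** *Let $x\in H^j(K)$ with $j+|I|\le n$, and suppose that $d_Ix=0$ over $K^I$. At cost at most $2n(2M)^{n-2}$ we can make $x=0$ over $K'$.*

**Proof.** Take $i\in I$ and put $y=d_{I\setminus i}x$. By (1), $y=\operatorname{Tr}(z)$ with $z\in H^*(K^{I\setminus i})$ of degree less than $n$. We may assume that $z$ is a polynomial in at most $(2M)^{n-2}$ classes of degree one. Make these classes monomial.

Then $z=z_0+\delta_iz_1$ with $z_0,z_1\in H^*(K^I)$. So $y=d_iz_1$, which vanishes over $K^{I\setminus i}$. Conclude by induction on $|I|$. ∎

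**Lemma 4.3.** *Let $x_I\in H^{j-|I|}(K)$, where $j\le n$. At a cost polynomial in $s,M$ we can achieve the following.*

1. *If $\sum_{|I|\ge k}d_Ix_I=0$ over $K$, then $x_I=0$ over $K'$ for all $I$ with $|I|=k$.*
2. *If $\sum_I\delta_Ix_I=0$ over $K'$, then $x_I=0$ over $K'$ for all $I$.*

**Proof.** In (1), restriction to $K^I$ gives $d_Ix_I=0$, and Lemma 4.2 applies.

In (2), argue by descending induction on $|I|$. The terms with larger index sets already vanish and can be dropped. The transfer from $K'$ to $K^I$ then gives $d_Ix_I=0$, and Lemma 4.2 applies again. ∎

For $W\subset H^1(K)$, let $\bar W$ and $\bar A(W)$ be the images of $W$ and $A(W)$ in $H^*(K')$.

**Lemma 4.4.** *Let $W\subset H^1(K)$ and $\bar W\subset W'\subset H^1(K')$. At a cost polynomial in $\dim W',s,M$, we can find $W_1\supset W$ with $\dim W_1\le\dim W+\dim W'$, and an algebra homomorphism $\pi:A(W')\to\bar A(W_1)$ in degrees $\le n$, compatible with the maps from $A(W)$.*

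Here $A(W')$ is formed before extending $K$, and $\bar A(W_1)$ afterwards.

**Proof.** Make a basis of a complement to $\bar W$ in $W'$ monomial. Send each basis element $c+\sum\chi_i\delta_i$ to $c$, and let $W_1$ be spanned by $W$ and these $c$. A relation in $\Lambda^jW'$ expands as $\sum\delta_Ix_I=0$, and its image under $\pi$ is $x_\emptyset$. Apply Lemma 4.3(2) to a basis of the relations. ∎

**Lemma 4.5.** *Let $x\in A(W)$ have degree $j<n$ and vanish over $K'$. At a cost polynomial in $\dim W,s,M$ we can achieve $x\in\sum d_iA(W_1)$, with $\dim W_1$ polynomial in $\dim W$ and $s$.*

**Proof.** For $j=1$ this is Kummer theory.

Let $j=2$, and suppose that $x$ vanishes over $K(\delta_1,\dots,\delta_t)$. By (1), $x=d_tg$ over $K(\delta_1,\dots,\delta_{t-1})$. Make $g$ monomial, $g=c+\sum_{i<t}\chi_i\delta_i$. The transfer which removes $\delta_i$ gives $\chi_id_td_i=0$ over $K^{\{i,t\}}$, so $\chi_i=0$ by Lemma 4.2. Thus $x-d_tc$ vanishes over $K(\delta_1,\dots,\delta_{t-1})$. By descending induction on $t$ we obtain $x=\sum d_tc_t$ with $c_t\in H^1(K)$.

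In general, lift $x$ to $\tilde x\in\Lambda^jW$. By Lemma 2.2 over $K'$, its image in $\Lambda W'$ is a consequence of quadratic relations, for some $W'$ of polynomial dimension. Apply $\pi$ from Lemma 4.4. It follows that $\tilde x$ lies in the ideal of $\Lambda W_1$ generated by the elements of degree $1$ and $2$ which vanish over $K'$. Apply the first two cases to a basis of these elements. ∎

**Proof of Theorem 4.1.** Let $D$ be the exterior algebra on formal variables $d_1,\dots,d_s$. For $W$ containing $V$ and the classes $d_i$, let $\mu:D\otimes A(W)\to A(W)$ be the multiplication map. Filter $D\otimes A(W)$ and its bar complex by the degree in $D$.

We show by induction on $k$ that, after enlarging $K$ and $W$, the cycle $\xi$ is homologous to $\mu(\xi_k)$ for some chain $\xi_k\in B_i(D\otimes A(W))$ of filtration $\ge k$. For $k=0$ take $\xi$ itself. For $k=n+1$ the chain is zero, which proves the theorem.

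Apply Lemma 4.3(1) to a basis of $\ker\mu$ in degrees $\le n$ adapted to the filtration. Then $\operatorname{gr}\ker\mu$ maps to zero in $D\otimes\bar A(W)$. The associated graded of the kernel of a tensor power of $\mu$ is spanned by tensors having a factor in $\operatorname{gr}\ker\mu$. Since $\mu(\partial\xi_k)=0$, the part of $\xi_k$ of degree $k$ in $D$ therefore maps to a cycle $\bar\xi_k$ in $B(D\otimes\bar A(W))$.

The algebra $D$ is Koszul. By the Künneth formula, the class of $\bar\xi_k$ lies in
$$\operatorname{Tor}^D_{k,k}\otimes\operatorname{Tor}^{\bar A(W)}_{i-k,\,n-k}.$$
This class dies when $\bar A(W)$ is replaced by a suitable $A(W')$ of polynomial size over $K'$. For $k=0$ this is the hypothesis. For $k>0$ it is Theorem 2.1 in weight $n-k$.

By Lemma 4.4, after enlarging $W$, the cycle $\bar\xi_k$ bounds in $B(D\otimes\bar A(W))$. Lift a bounding chain to a chain $\eta\in B_{i+1}(D\otimes A(W))$ of degree $k$ in $D$.

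The degree $k$ part of $\xi_k-\partial\eta$ is then a sum of tensors, each having a factor $d_I\otimes x$ with $x$ vanishing over $K'$. Since $i\ge2$, the degree of $x$ is less than $n$. By Lemma 4.5 we can write $x=\sum d_jx_j$. Replace the factor by $\sum d_Id_j\otimes x_j$. This raises the filtration without changing the image under $\mu$, and it defines $\xi_{k+1}$.

There are $n+1$ rounds. Each applies the lemmas to polynomially many elements, and none of the bounds on dimensions involves $M$. ∎

## 5. Reduction to subspaces of small dimension

In this section $c$ denotes constants depending only on $n$.

**Proposition 5.1.** *Let $E$ be a field in which every class of degree $\le n$ lies in some $A(W)$ with $\dim W\le\ell$. Let $\ell=a_0\le a_1\le\dots\le a_n$. Suppose that for each $r<n$, every subspace of $H^1(E)$ of dimension at most $ca_r$ is contained in one of dimension at most $a_{r+1}$ which kills its groups $\operatorname{Tor}_{i,n}$, $i<n$.*

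*If $\dim V\le N$ and $N\ge2$, then every cycle of degree $<n$ in $B(A(V))$ bounds in $B(A(W))$ for some $W$ with $\dim W\le N^ca_n$.*

**Proof.** Put $A=A(V)$ and discard degrees above $n$. By a subalgebra we mean a graded subspace of $A_{>0}$ closed under multiplication. For a finite set $\mathcal Q$ of subalgebras form the double complex
$$T(\mathcal Q)=\bigoplus_{U_0\subsetneq\dots\subsetneq U_r\text{ in }\mathcal Q}B(U_0)[r],$$
with its augmentation $\epsilon:T(\mathcal Q)\to B(A)$. Call $\mathcal Q$ *small* if it has at most $N^c$ members, each of dimension at most $c$.

*Step 1. There is a small $\mathcal Q$ for which $\epsilon$ is onto on homology.*

The rows of $T(\mathcal Q)$ compute the homology of the poset $\mathcal Q$ with coefficients in sums of functors $\Phi(U)=U_{j_1}\otimes\dots\otimes U_{j_i}$. Augment each row by $\Phi(A)$.

We claim that every small $\mathcal Q$ lies in a small $\mathcal Q'$, with a larger constant, such that the inclusion is zero on the homology of all augmented rows. Granting this, start from the empty set and apply the claim $n$ times. Since there are $n$ rows, the composite is zero on the homology of the augmented total complex. This is Step 1.

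To prove the claim, choose a homogeneous basis $b_1,b_2,\dots$ of $A_{>0}$. Let $\varepsilon_t$ be the coordinate projections, and put $\pi_t=\varepsilon_1+\dots+\varepsilon_t$. Let $\mathcal Q'$ consist of the subalgebras generated by at most $n$ of the $b_t$ and at most $n$ of the spaces $\pi_t(U)$, for a single $U\in\mathcal Q$.

Let $\theta=\theta_1\otimes\dots\otimes\theta_i$, where each $\theta_k$ is some $\pi_t$ or $\varepsilon_t$. Let $\theta_*U\in\mathcal Q'$ be generated by the corresponding spaces $\pi_t(U)$ and vectors $b_t$. The monotone map $U\mapsto\theta_*U$ and the natural map $\theta:\Phi(U)\to\Phi(\theta_*U)$ induce
$$[\theta]:H_*(\mathcal Q,\Phi)\to H_*(\mathcal Q',\Phi).$$

This map does not change if $\theta_*$ is replaced by a larger monotone map, because comparable maps of posets are homotopic. We may therefore compare three such maps using the subalgebra which contains both $\pi_t(U)$ and $b_t$. This gives, in each tensor slot,
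$$[\cdots\pi_t\cdots]=[\cdots\pi_{t-1}\cdots]+[\cdots\varepsilon_t\cdots].$$

The inclusion $\mathcal Q\subset\mathcal Q'$ corresponds to the case where all $\theta_k$ are the identity. So it induces the sum of the maps $[\varepsilon_{t_1}\otimes\dots\otimes\varepsilon_{t_i}]$. For each of these, $\theta_*$ is constant, and the map factors through the augmentation to $\Phi(A)$. Finally, $H_0(\mathcal Q',\Phi)\to\Phi(A)$ is onto. The claim follows.

*Step 2.* Restrict $T(\mathcal Q)$ to total degrees $<n$. For each flag $\sigma=(U_0\subsetneq\dots\subsetneq U_r)$ with $r<n$, we define a subspace $W_\sigma$ of dimension at most $a_{r+1}$, by induction on $r$.

Choose a subspace $W'_\sigma$ containing the $W_\tau$ for all proper subflags $\tau$, and such that $U_r\subset A(W'_\sigma)$. We can take $\dim W'_\sigma\le ca_r$. Let $W_\sigma\supset W'_\sigma$ be given by the hypothesis.

We construct a null-homotopy $h$ of $\epsilon:T(\mathcal Q)\to B(H^*(E))$ which carries the summand $\sigma$ into $B(A(W_\sigma))$. Suppose that $h$ is defined on shorter flags, and let $\partial''$ be the flag differential. Then $\epsilon-h\partial''$ is a chain map from the summand $\sigma$ to $B(A(W'_\sigma))$. In $B(A(W_\sigma))$ it becomes zero on homology. It is then null-homotopic, since these are complexes of vector spaces, and this defines $h$ on $\sigma$.

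By Step 1, the given cycle bounds in $B(A(W))$ for $W=V+\sum_\sigma W_\sigma$. The number of flags is at most $N^c$. ∎

## 6. Proof of the main theorem

Let $V\subset H^1(F)$. A *system of size $w$* is a vector space $\mathbb W\supset V$ of dimension at most $w$, together with a subspace $\Sigma\subset\Lambda^2\mathbb W$. A *solution* over $F_1/F$ is a linear map $\mathbb W\to H^1(F_1)$ which extends the restriction map on $V$ and sends $\Sigma$ to zero in $H^2(F_1)$. Specializations take solutions to solutions.

We shall also prove the statement

**(B$_m$)** *Let $E$ be $m$-closed, $F\subset E$, and let $\rho\in H^2(F)$ be a sum of $r$ symbols with $\rho_E=0$. Then $\rho$ vanishes over a finitely generated subextension of transcendence degree at most $\lceil r/m\rceil(7p)^m$.*

It holds for $m=1$: adjoin an $E$-point of the Severi–Brauer variety of each symbol.

**Lemma 6.1.** *Suppose that a system of size $w$ has a solution over an $m$-light extension of $F$.*

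1. *If $F$ is $p$-special and $m\ge2w$, the system has a solution over $F$.*
2. *If (B$_m$) holds, there is a smooth projective $m$-isotropic $X/F$ with $\dim X\le2w^37^m(p^m-1)$, such that the system has a solution over every field over which $X$ has a point.*

**Proof.** We may take the extension to be $m$-closed. Adjoin to $F$ at most $w$ of its elements representing the solution. A basis of $\Sigma$ gives at most $w^2/2$ classes, each a sum of at most $w/2$ symbols, which remain to be killed.

For (1), adjoin points of their Severi–Brauer varieties. The resulting subfield has transcendence degree less than $p^{2w}-1$, so Lemma 3.2(3) applies.

For (2), use (B$_m$) to obtain a subfield of transcendence degree at most $w^3(7p)^m$. Let $X$ be its model, and specialize. ∎

**Lemma 6.2.** *Let $n\ge2$ and $\ell=(2m+2)^{n-1}$. Assume (B$_m$), (L$_{n,m}$), and (L$_{j,m+1}$) for $j<n$. Assume also the conclusion of Lemma 2.2, with a bound $\dim W\le(3\ell)^{C'}$, for all $V$ of dimension at most $3\ell$ over $p$-special fields. If $p$ is large in terms of $n$ and $C'$ only, then (L$_{n,m+1}$) holds.*

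**Proof.** Let $E$ be $(m+1)$-closed. Every class is a sum of symbols. So it suffices to treat a class $x\in A(V)$ of degree $n$ with $\dim V\le\ell+n$.

Over an $m$-light $m$-closed extension, $x\in A(W_0)$ with $\dim W_0\le(2m)^{n-1}$. Apply Lemma 2.2 to $V+W_0$. We get a system of size $w\le(3\ell)^{C'}$, each solution of which expresses $x$ through $(2m)^{n-1}$ generators. Let $X/E$ be given by Lemma 6.1(2).

If $p$ is large, then for every $m$ the number $(p^m-1)/2$ exceeds both $2w^37^m$ and the costs incurred below. Theorem 3.4(a) gives $K/E$ such that, over $K'=K(\delta)$, the class $x$ is expressed through $(2m)^{n-1}$ generators. Make them monomial. Then $x=x_0+\delta x_1$ over $K'$, where $x_0,x_1\in H^*(K)$ and $x_0$ involves at most $(2m)^{n-1}$ generators.

By Lemma 4.3(2), whose proof uses only (L$_{j,m+1}$) for $j<n$, the class $x-x_0$ vanishes over $K'$. After a light extension, (1) gives $x=x_0+dy$, with $y$ involving at most $(2m+2)^{n-2}$ generators. Since
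$$(2m)^{n-1}+1+(2m+2)^{n-2}\le\ell,$$
a specialization to $E$ completes the proof. ∎

**Lemma 6.3.** *For $p$ larger than an absolute constant, (B$_m$) and (L$_{2,m}$) hold for all $m$.*

**Proof.** Assume both for $m$. Lemma 6.2 gives (L$_{2,m+1}$), since Lemma 2.2 is trivial for $n=2$. So over an $(m+1)$-closed field $E$, every class of degree two is a sum of $m+1$ symbols.

Cut $\rho$ into blocks of $m+1$ symbols. Rewrite each intermediate partial sum over $E$ with $m+1$ symbols, adjoining $2m+2$ elements to $F$ each time. Then $\rho$ becomes a sum of $\lceil r/(m+1)\rceil$ classes, each of which has at most $3(m+1)$ symbols and vanishes over $E$. Let $\rho'$ be one of them.

Apply (B$_m$) inside an $m$-light $m$-closed extension of $E$. We get a smooth projective $X$ over the enlarged $F$, with $\dim X\le6(7p)^m$, such that $\rho'$ vanishes over its function field and $X_E$ is $m$-isotropic.

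For $p\ge169$, Theorem 3.4(a) applies with $\nu=12\cdot7^m$. It shows that $\operatorname{Sym}^pX$ has a point over an $(m+1)$-light extension of $E$, and hence over $E$. Over the residue field of this point $\rho'$ has index at most $p$. So it is killed by adjoining an $E$-point of a Severi–Brauer variety of dimension at most $p-1$.

The transcendence degree per block is at most
$$(2m+2)+6p(7p)^m+p-1\le(7p)^{m+1}.\qquad∎$$

Now let $n\ge3$. Assume Theorem 2.1 in weights $<n$, and (L$_{j,m}$) for all $j<n$ and all $m$.

**Proposition 6.4.** *There is a constant $c_1$, depending only on $n$, with the following property. Let $F$ be $p$-special, and let $\xi\in B_i(A(V))$ be a cycle, $2\le i<n$. Suppose that over an $m$-light extension it bounds in $B(A(W))$ with $\dim W\le w$. Put $u=2^mw$. If $p^m\ge u^{c_1}$, then $\xi$ bounds over $F$ in $B(A(W_1))$ with $\dim W_1\le u^{c_1}$.*

**Proof.** First we encode the hypothesis by a system. Lift $\xi$ to $\tilde\xi\in B(\Lambda V)$, and lift a bounding chain to $\tilde\eta\in B(\Lambda W)$. Then $\tilde\xi-\partial\tilde\eta$ is a sum of tensors, each having a factor which is a relation of degree $<n$. After an extension of degree prime to $p$, Lemma 2.2 derives these relations from quadratic ones. So there is a system of size $w_1$, polynomial in $w$, which is solvable over an $m$-light extension and each solution of which makes $\xi$ a boundary.

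Take $X$ from Lemma 6.1(2), and put $s=2w_1^37^m$. Let $w_2$ be the bound on dimension in Theorem 4.1 for the parameters $w_1,s$. Let $w_3$ be the size of the system obtained from $w_2$ by the construction just given. Neither number depends on $M$, so we may put $M=2w_3+m+s$.

All these numbers, and the cost in Theorem 4.1, are polynomial in $u$. If $c_1$ is large, they are therefore less than $(p^m-1)/2$.

Theorem 3.4(b) gives an $S$-field $K$ of capacity $(p^m-1)/2$ with $X(K')\ne\emptyset$. By Theorem 4.1, over an extension of $K$ of positive capacity, $\xi$ bounds on $w_2$ generators. This extension is $M$-light over $F$. By Lemma 6.1(1), the corresponding system of size $w_3$ has a solution over $F$. ∎

We can now prove Theorem 2.1 in weight $n$, by induction on $N$. Let $c$ be the constant of Proposition 5.1. We choose constants in the following order.

- $C=C_n$, large in terms of $n$, $c$ and $c_1$.
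- $N_0$, large in terms of $n$ and $C$.
- $p_n$, large in terms of all of these.

The complex $B(A(V))$ has dimension at most $(2N)^n$. So it suffices to kill a single cycle $\xi$ using at most $N^C/(2N)^n$ generators.

*Suppose that $N\le N_0$.* Over a $1$-closed field $H^j=0$ for $j\ge2$, so $\xi$ becomes zero there. Apply Proposition 6.4 with $m=1$ and $w=N$. This is possible for $p\ge(2N_0)^{c_1}$, and it gives the bound $(2N)^{c_1}$.

*Suppose that $N>N_0$.* Put $m=\lceil\log_2N\rceil$ and $\ell=(2m)^{n-1}$. The theorem in weight $n$ is known, with exponent $C$, in all dimensions less than $N$. Since $3\ell<N$, Lemmas 2.2 and 6.2 give (L$_{n,m'}$) successively for all $m'\le m$.

Define $a_0=\ell$ and $a_{r+1}=(ca_r)^C$. These numbers are bounded by a power of $\log N$, so $ca_n<N$. Hence Proposition 5.1 applies over an $m$-light $m$-closed extension of $F$. It shows that $\xi$ bounds there on $w=N^{c+1}$ generators.

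Then $u=2^mw\le N^{c+3}$, while $p^m\ge N^{\log_2p}$. So Proposition 6.4 applies for large $p$, and it gives the bound $N^{(c+3)c_1}$.

In both cases the bound is at most $N^C/(2N)^n$ by the choice of $C$. The theorem now holds in weight $n$, and Lemma 6.2 gives (L$_{n,m}$) for all $m$. The induction on $n$ is complete, and Theorem 2.1 is proved. ∎

## 7. Some applications

Fields may again have any characteristic different from $p$.

### 7.1. The Koszul conjecture in bounded weight

An algebra is Koszul if its groups $\operatorname{Tor}_{i,j}$ vanish for all $i\ne j$.

**Theorem 7.1.** *Let $p\ge p_n$ and let $F$ be $p$-special. Then*
$$\operatorname{Tor}^{K^M_*(F)/p}_{i,j}(\mathbb F_p,\mathbb F_p)=0\qquad\text{for all }i\ne j,\ j\le n.$$

**Proof.** The algebra is the filtered union of the $A(V)$, and Tor commutes with filtered colimits. Apply Theorem 2.1. ∎

### 7.2. The length of relations

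The definition of Milnor K-theory puts no bound on the number of auxiliary elements needed to show that a sum of symbols vanishes. The next result gives one which is independent of the field and of $p$.

**Theorem 7.2.** *For every $n\ge2$ there is a constant $C$ with the following property. Let $p\ge p_n$, let $F$ be $p$-special, and suppose that $\sum_{i=1}^r\{a_{i1},\dots,a_{in}\}=0$ in $K_n^M(F)/p$. Then the $a_{ij}$ lie in a subspace $W\subset F^*/p$ of dimension at most $(nr)^C$ such that $\sum_i a_{i1}\wedge\dots\wedge a_{in}$ belongs to the ideal of $\Lambda W$ generated by $\ker(\Lambda^2W\to K_2^M(F)/p)$.*

**Proof.** This is Lemma 2.2 applied to the span of the $a_{ij}$. ∎

### 7.3. Generic splitting varieties

**Theorem 7.3.** *Let $n\ge2$ and $p\ge p_n$, and let $k$ be any field containing a primitive $p$-th root of unity. For every $\alpha\in K^M_n(k)/p$ there is a smooth geometrically integral variety $X/k$ such that, for every extension $F/k$,*
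$$\alpha_F=0\iff X_F\text{ has a closed point of degree prime to }p.$$
*One can take for $X$ a torsor under a torus over $\mathbb G_m^w$, with $w$ polynomial in the symbol length of $\alpha$.*

**Proof.** Write $\alpha$ as a sum of $r$ symbols, with entries $a_1,\dots,a_{nr}$, and put $w=(nr)^C$ as in Theorem 7.2. Let $T=\mathbb G_m^w$. Let $\tilde T\to T$ be the torsor under $G=\mu_p^{nr+w}$ obtained by adjoining $p$-th roots of the $a_i$ and of the coordinates. Identify $\mu_p$ with $\mathbb F_p$. The presentation of $\alpha$ defines a cocycle $a\in Z^n(G,\mu_p)$.

Let $\mathcal G=R_{\tilde T/T}\mathbb G_m$, and let $C^*$ be the total complex of cochains of $G$ with values in $[\mathcal G\xrightarrow{p}\mathcal G]$. This is a complex of tori over $T$. Put
$$X=\{b\in C^{n-1}:\partial b=a\}.$$
Étale locally $\mathcal G$ is coinduced, so $C^*$ is exact in positive degrees. Hence $X$ is a torsor under the image of $C^{n-2}$, which is a torus.

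Let $t\in T(F)$, and let $F_t$ be the corresponding Galois algebra. By Hilbert's Theorem 90, the complex $C^*_t(F)$ computes
$$\mathcal H^*=H^*(G,\tau_{\le1}R\Gamma(F_t,\mu_p)).$$
The inflation map factors as
$$H^*(G,\mu_p)\to\mathcal H^*\to H^*(F,\mu_p).$$
The first map is $H^*(G,\mathbb F_p)$-linear. The second is injective in degrees $\le2$, because its cone is the cohomology of a complex concentrated in degrees $\ge2$. The fibre $X_t$ has an $F$-point exactly when $a$ vanishes in $\mathcal H^n$.

Thus a point of $X$ kills $\alpha$. By transfer, a closed point of $X_F$ of degree prime to $p$ forces $\alpha_F=0$.

Conversely, let $\alpha_F=0$. We may pass to a $p$-special extension which is a union of extensions of degree prime to $p$. Choose $t$ so that its coordinates span the space $W$ of Theorem 7.2. Then the class of $a$ lies in the ideal generated by classes of degree $\le2$ which vanish in $H^*(F,\mu_p)$. These classes vanish in $\mathcal H^*$, and so does $a$. Hence $X_t$ has a point. ∎
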